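\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathpazo}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\h}{\mathsf h}
\DeclareMathOperator{\haf}{haf}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\title{Subexponential Approximation of the Hafnian\\in Deterministic Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the number of perfect matchings of an arbitrary $n$-vertex graph
can be approximated within a factor $\exp(o(n))$ in deterministic polynomial
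time. More generally, this holds for the hafnian of every nonnegative rational
matrix. Kudria, Luo, and Majid recently obtained such a guarantee for bipartite
graphs.

Their relaxation leaves vertices unmatched, which discards parity constraints
that matter in general graphs. We relax to subgraphs with odd degrees instead.
A random walk argument locates odd cuts that can be reweighted at almost no
cost. A partition theorem for finite metric spaces then reduces the reweighted
sum to correlation decay and one concave program.
\end{abstract}

\section{Introduction}
Counting perfect matchings is a standard test of whether approximate counting
needs randomness. A symmetric matrix $A\in\mathbb Q_{\ge0}^{n\times n}$ with
zero diagonal describes a weighted graph, and the total weight of its perfect
matchings is the \emph{hafnian}
\[
 \haf(A)=\sum_{M\text{ perfect matching}}\ \prod_{uv\in M}A_{uv}.
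\]
For a bipartite graph this is a permanent.

Randomized approximation schemes are known for the permanent~\cite{JSV} and,
since September 2026, for the hafnian~\cite{OAIa,LM}. Deterministic polynomial
time algorithms for the permanent lost a factor $c^n$ for almost thirty years.
Kudria, Luo, and Majid~\cite{KLM} then reached $\exp(o(n))$, and Dong and
Jain~\cite{DJ} independently reached $(1+\eps)^n$. Both proofs use a correlation
inequality that is false outside bipartite graphs. To our knowledge, no
deterministic polynomial time $(1+\eps)^n$ approximation was known for general
graphs, even unweighted ones of bounded degree.

We remove the bipartite assumption, with no condition on degrees, weights, or
connectivity.

\paragraph{Computational model.}
The entries of $A$ are fractions written in binary, of total length $S$, and
time is measured in bit operations. Edmonds's algorithm~\cite{Edm} decides
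whether $\haf(A)=0$, so we assume $\haf(A)>0$.

\begin{theorem}[Subexponential factor]\label{thm:poly}
A deterministic algorithm running in time $\poly(S)$ computes positive
rationals $L,U$ with
\[
 L\le\haf(A)\le U,\qquad \log(U/L)=o(n).
\]
The $o(n)$ term does not depend on the entries of $A$.
\end{theorem}

This follows from a bound in which the accuracy does not affect the degree of
the polynomial.

\begin{theorem}[Prescribed error per vertex]\label{thm:main}
There are a computable function $f$ and a deterministic algorithm that, given
$A$ and a rational $0<\eps\le1/2$, computes in time $f(1/\eps)\poly(S)$ positive
rationals $L\le\haf(A)\le U$ with $\log(U/L)\le\eps n$.
\end{theorem}

The same guarantees hold for the total weight of the matchings with any
prescribed number $k$ of edges. Indeed, add $n-2k$ vertices joined to every
original vertex by edges of weight one. The new hafnian is $(n-2k)!$ times that
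total.

Our $f$ is a tower of exponentials of fixed height. For the permanent, the error
$O(n(\log\log n)^2/\log n)$ of~\cite{KLM} is therefore much smaller than ours. We
do not obtain a deterministic fully polynomial approximation scheme.

\section{Technical overview}
This section is informal, and the proofs do not depend on it.

\subsection{A relaxation that remembers parity}
A perfect matching crosses the boundary of a vertex set $B$ a number of times
congruent to $|B|$ modulo two. Picture a long strip of bounded width inside a
nonbipartite graph. Its configurations fall into two classes, according to the
parity with which they cross the strip. The two classes can grow at different
exponential rates, and the rest of the graph may force the slower one. Two
unmatched vertices, one at each end, release the faster one. Thus very few
unmatched vertices can change the count by an exponential factor.

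We therefore sum over all edge sets in which every vertex has odd degree. Let
$Z(t)$ be this sum at edge weights $t$. Every parity constraint survives. As
in~\cite{KLM}, we compensate for the change of weights by a maximum over perfect
matchings:
\[
 \haf(A)\le Z(t)\max_{M\text{ perfect}}\ \prod_{e\in M}A_e/t_e .
\]
The logarithm of the right side is convex in $\log t$.

\subsection{Raising the weights across odd cuts}
The bound is nearly exact when $t$ is a tiny multiple of $A$, but then $Z(t)$ is
no easier than the hafnian. We show that it stays accurate at some $t$ with
$Z(t)\ge\exp(-O(n/\eps))$. The main step says that if $Z(t)\le\e^{-\Lambda n}$,
then some odd cut is crossed at most $1+O(\Lambda^{-2})$ times on average.
Raising the weights on that cut increases $\log Z$ at rate at least one and
loosens the bound at rate $O(\Lambda^{-2})$. The loss is integrable in $\Lambda$.

\subsection{Evaluating the reweighted sum}
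Think of an edge of small weight as long. When $Z(t)\ge\e^{-O(n)}$, a typical
edge set has total length $O(n)$. We partition the resulting metric space so
that each part meets the outside through one hub, or through two hubs if it is a
small piece of a strip. Parts with one hub are handled by correlation decay, and
parts with two hubs by enumeration. The hubs are then coupled by a concave
program, which chooses the parity of every strip. The result is a lower bound on
$Z$ that is valid at all weights and nearly exact at $t$. Such bounds suffice to
run the ellipsoid method.

\section{Related work}
\paragraph{Hafnians under additional assumptions.}
Barvinok~\cite{Bar} gave a deterministic quasipolynomial scheme for entries in a
fixed positive interval, and Yi~\cite{Yi} gave a fully polynomial one for a class
of dense inputs. Rudelson, Samorodnitsky, and Zeitouni~\cite{RSZ} proved a
subexponential error bound for a randomized estimator under an expansion
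hypothesis. \v{S}tefankovi\v{c}, Vigoda, and Wilmes~\cite{SVW} showed that
blossoms obstruct the Markov chain of~\cite{JSV}.

\paragraph{The bipartite algorithms.}
From~\cite{KLM} we take the compensated upper bound, the idea of integrating its
loss, and an algorithm for matchings with bounded weighted degree. Our
reweighting theorem plays the role of the weight bounds in~\cite{KLM,DJ}. It is
also related to the theorem of Kahn and Kayll~\cite{KK} on marginals in the
interior of the matching polytope.

\paragraph{Other borrowed ideas.}
Sums over subgraphs with prescribed degree parities are the high temperature
expansion of the Ising model, used algorithmically in~\cite{JS}. We use their
coupling with percolation~\cite{GJ} and Fisher's triangle gadget~\cite{Fis}. Our
search for odd cuts is modeled on Seb\H{o}'s level sets for minimum
joins~\cite{Seb}. We also use strong components~\cite{BK}, maximum adjacency
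orderings~\cite{NI}, the ball growth construction~\cite{Jer,San}, spanning trees
with many leaves~\cite{KW}, and partitions by a random radius~\cite{CKR}. The
comparison of Hessians with the dimension of a face in Section~\ref{sec:entropy}
follows our recollection of~\cite{OAIb}, which concerns the perfect matching
polytope and errors of order $n$. We prove the version that we need.

\section{Preliminaries}
\paragraph{Notation.}
Let $G=(V,E)$ be the graph of nonzero entries. The hafnian factors over
components, so we assume that $G$ is connected. The letter $C$ denotes absolute
constants that may change between occurrences. We write $\delta(B)$ for the edges
leaving $B$, $x(F)=\sum_{e\in F}x_e$, $t^J=\prod_{e\in J}t_e$, and $\h$ for binary
entropy with natural logarithms. In a symmetric difference, a vertex stands for
its singleton.

The set of odd-degree vertices of $J\subseteq E$ is $\partial J$, and $J$ is a
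\emph{$T$-join} if $\partial J=T$. Put
\[
 Z_T(t)=\sum_{\partial J=T}t^J,\qquad Z=Z_V,\qquad
 \W=\{t\in(0,1]^E:t(\delta(v))\le1\text{ for all }v\}.
\]
A random $T$-join has probability proportional to $t^J$. We write $\mu_e$ for the
probability that a random $V$-join contains $e$.

A \emph{monomial} is a function $c\prod_et_e^{\alpha_e}$ with $c>0$ and real
exponents. If $Y$ is a sum of monomials, then $\log Y$ is convex in $\log t$. Its
tangent plane at $t$ gives the \emph{tangent monomial}, which equals $Y$ at $t$
and is at most $Y$ everywhere.

\begin{fact}[Joins]\label{fact:joins}
Let $0<t\le1$, and let $T,T'$ have even size.
\begin{enumerate}
\item[(a)] If $T\triangle T'=a\triangle b_1\triangle b_2\triangle b_3$, then
$Z_TZ_{T'}\le\sum_{i=1}^3Z_{T\triangle a\triangle b_i}Z_{T'\triangle a\triangle b_i}$.
\item[(b)] Replacing $T$ by $T\triangle a\triangle b$ changes the expected degree
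of each vertex in a random join by at most $2$.
\item[(c)] If a random $T$-join contains $e=uv$ with probability $p$, then
$t_eZ_{T\triangle u\triangle v}/Z_T=p+t_e^2(1-p)$.
\item[(d)] A random $T$-join has at most $n+2t(E)$ edges on average.
\end{enumerate}
\end{fact}
\begin{proof}
In (a), if two of the four vertices coincide, then one summand equals the left
side. Otherwise, for a $T$-join $J$ and a $T'$-join $J'$, choose a simple path $P$
in $J\triangle J'$ from $a$ to some $b_i$, as a function of $J\triangle J'$ alone.
The map $(J,J')\mapsto(J\triangle P,J'\triangle P)$ is injective and preserves
weight. When $T'=T\triangle a\triangle b$, the same construction is a bijection.
So $J\triangle P$ is a random $T'$-join, which gives (b). For (c), use the
bijection $J\mapsto J\triangle\{e\}$.

For (d), add each edge outside the join independently with probability $t_e$,
obtaining $\omega$. The law of $\omega$ is the product measure with parameters
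$t$, weighted by the number of $T$-joins in $\omega$. That number doubles when an
edge closes a cycle. So $e$ lies on a cycle of $\omega$ with probability at most
$2t_e$, and $\omega$ has at most $n$ other edges.
\end{proof}

A vertex set in a weighted graph is \emph{$\kappa$-connected} if every cut of its
induced subgraph has weight at least $\kappa$. Singletons qualify. The maximal such
sets partition the vertices, and we call them \emph{$\kappa$-components}.

\begin{fact}[Strong components]\label{fact:strong}
The edges between any $q$ distinct $\kappa$-components have total weight at most
$\kappa(q-1)$. If $B$ is $1$-connected for weights $w$, then every function $g$
on $B$ satisfies $\max g-\min g\le\sum_{uv\subseteq B}w_{uv}|g(u)-g(v)|$.
\end{fact}
\begin{proof}
For $q\ge2$, the union has a cut of weight below $\kappa$, and this cut splits no
component. Recurse on both sides. For the second claim, integrate over the level
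sets of $g$.
\end{proof}

\begin{fact}[{\cite[Theorem~7.1]{KLM}}]\label{fact:klm}
Take a simple graph on $N$ vertices with positive rational edge weights summing
to at most $\Gamma\ge1$ at each vertex, and let $0<\xi<1/4$. One can
deterministically enclose the logarithm of the total weight of all matchings in
an interval of width $\xi N$, and each edge probability $\nu_e$ in an interval of
width $\xi\nu_e$. The time is a polynomial in the input length times
$\exp(O(\sqrt\Gamma\log^2(\Gamma/\xi)))$.
\end{fact}

We also use two results of Edmonds and Johnson~\cite{EJ}. Linear functions can be
optimized over $T$-joins in polynomial time. The vectors that dominate a convex
combination of $T$-joins are the $x\ge0$ with $x(\delta(B))\ge1$ whenever
$|B\cap T|$ is odd.

\section{The hafnian approximation algorithm}
For $y\in\mathbb R^E$, define
\[
 c(y)=\max_{M\text{ perfect}}\sum_{e\in M}(\log A_e-y_e),\qquad
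 \Phi(y)=\log Z(\e^y)+c(y).
\]
Perfect matchings are $V$-joins, so $\Phi\ge\log\haf(A)$. The theorems follow from
two propositions, proved in Sections~\ref{sec:reweight} and~\ref{sec:lower}.

\begin{proposition}[Reweighting]\label{prop:reweight}
There is an absolute constant $C_0$ such that for each $0<\eps\le1/2$, some $y^*$
with $\e^{y^*}\in\W$ and $\|y^*\|_\infty\le\poly(S,1/\eps)$ satisfies
\[
 \Phi(y^*)\le\log\haf(A)+\eps n,\qquad c(y^*)\le\log\haf(A)+C_0n/\eps .
\]
\end{proposition}

\begin{proposition}[Monomial lower bounds]\label{prop:lower}
Given rational $t\in\W$, $a\ge1$, and $0<\eps\le1/2$, one can compute a monomial
$M$ with $M\le Z$ throughout $\W$. If $Z(t)\ge\e^{-an}$, then also
$M(t)\ge\e^{-\eps n}Z(t)$. The time is a computable function of $a/\eps$ times a
polynomial of absolute degree in the input length.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:poly} and~\ref{thm:main}]
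Put $a=C_0/\eps+1$. We test a guess $g$ by running the ellipsoid
method~\cite{GLS} in a box $[-W,0]^E$, where $W=\poly(S,1/\eps)$ exceeds
$\|y^*\|_\infty+1$. At a center $y$, proceed as follows.
\begin{enumerate}
\item If $y$ is outside the box, or $\e^y\notin\W$, or $c(y)>g+an$, cut by the
violated convex constraint. A maximum weight perfect matching gives $c(y)$ and a
subgradient.
\item Otherwise compute $M$ at $t=\e^y$. If $\log M(\e^y)+c(y)>g+2\eps n$, cut
using the convex function $y'\mapsto\log M(\e^{y'})+c(y')$.
\item Otherwise accept.
\end{enumerate}
Reject once the volume falls below $(\eps/2)^{|E|}$. This takes polynomially many
steps.

Suppose $\log\haf(A)\le g$. On the cube $y^*-[\eps/2,\eps]^E$, the value of $Z$ is
at most its value at $y^*$, and $c\le c(y^*)+\eps n/2$. No cut removes a point of
this cube, so the test accepts.

Suppose $\log\haf(A)>g+3\eps n$. A center that passes step 1 has
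$\log Z(\e^y)=\Phi(y)-c(y)\ge-an$. Hence
$\log M(\e^y)+c(y)\ge\Phi(y)-\eps n>g+2\eps n$, and the test rejects.

Bisection on $g$ locates $\log\haf(A)$ within $4\eps n$. All logarithms,
exponentials, and monomial exponents are computed to polynomially many bits, and
$\e^y$ is replaced by a nearby rational point of $\W$. The box and the exponents
have polynomial size, and the cube satisfies every constraint with slack.
Rounding therefore adds at most $\eps n$ to the width. Rescaling $\eps$ proves
Theorem~\ref{thm:main}. For Theorem~\ref{thm:poly}, let $\eps$ tend to zero slowly
enough that $f(1/\eps)=O(n)$.
\end{proof}

\section{The entropy of joins}\label{sec:entropy}
Both propositions use the following estimate. Take any loopless multigraph and any
$T$. Let $Q$ be the convex hull of its $T$-joins. For $x\in Q$, let $H(x)$ be the
largest entropy of a distribution on $T$-joins with mean $x$.

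\begin{lemma}\label{lem:entropy}
With $s_v=\sum_{e\ni v}x_e(1-x_e)$, we have
$H(x)\ge\sum_e\h(x_e)-40\sum_v\sqrt{s_v}$.
\end{lemma}

\begin{lemma}\label{lem:face}
If the multigraph has $n'$ vertices and a face of $Q$ contains a point with no
integral coordinate, then that face has codimension at most $3n'$ in the space of
edge vectors.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
The function $H$ is concave and upper semicontinuous on a polytope, hence
continuous. Let $x$ maximize $\sum_e\h(x_e)-H(x)-40\sum_v\sqrt{s_v}$. This
expression vanishes at vertices of $Q$, so suppose that $x$ is not a vertex. Delete
the edges where $x$ is integral, adjusting $T$, and delete isolated vertices. Let
$n'\ge1$ vertices and $m$ edges remain.

The point $x$ is in the relative interior of a face, of dimension $k$ say. Let $J$
have the maximum entropy distribution with mean $x$, and put $\xi=\1_J-x$. Along the
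face, $H$ is smooth and its Hessian is minus the inverse of the covariance of $\xi$.
The second derivative of our expression in direction $\xi$ is nonpositive. Taking
its expectation gives
\[
 -m+k+40\sum_v\left(\sqrt{s_v}+\frac{\Var N_v}{4s_v^{3/2}}\right)\le0,
 \qquad N_v=\sum_{e\ni v}|1-2x_e|I_e,
\]
where $I_e$ indicates that $e$ takes its less likely state. If $s_v\le1/100$, then
$\E N_v\le2s_v$ and $\E N_v^2\ge0.9s_v$, so $\Var N_v\ge s_v/2$. Each parenthesis is
therefore at least $1/10$. This gives $m-k\ge4n'$, contrary to
Lemma~\ref{lem:face}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:face}]
The face minimizes some linear cost. Replace $x_e$ by $1-x_e$ on edges of negative
cost and adjust $T$, so that the cost is nonnegative. Let $E_0$ be the edges of cost
zero. Their fundamental cycles give at least $|E_0|-n'$ independent directions in
the face, all supported on $E_0$.

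The projection of the face to the other edges is the optimal face for joins in the
graph with $E_0$ contracted. All costs there are positive, and the projection
contains a positive point. By~\cite{EJ}, its affine hull is cut out by tight odd
cuts. Two crossing tight odd cuts can be replaced by two noncrossing ones with the
same sum of incidence vectors. So, by the standard uncrossing argument~\cite{ELP}, a
laminar family of at most $2n'$ tight cuts spans them all.
\end{proof}

\section{Reweighting along odd cuts}\label{sec:reweight}
\begin{lemma}[A nearly tight cut]\label{lem:cut}
There is an absolute constant $C_1$ with the following property. Suppose
$0<t\le1$, $t(E)\le n$, $\Lambda\ge C_1$, and $\log Z(t)\le-(\Lambda+C_1)n$. Then some
set $B$ of odd size has
\[
 \mu(\delta(B))+t(\delta(B))\le1+\Lambda^{-2}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:reweight}]
Let $a=C/\eps$ with $C$ large. Every $V$-join other than a perfect matching has more
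than $n/2$ edges. So for a suitable $\beta\ge\exp(-\poly(S,a))$, the weights
$t^0=\beta A$ satisfy
\[
 Z(t^0)\le\e^{1/a}\beta^{n/2}\haf(A),\qquad t^0(E)\le1/a,\qquad \Lambda(t^0)\ge a,
\]
where $\Lambda(t)=-n^{-1}\log Z(t)-C_1$. Given numbers $s_B\ge0$ for the odd sets $B$,
put $t_e=t^0_e\exp(\sum_{B:e\in\delta(B)}s_B)$. Consider the $s$ for which $t\le1$,
$\Lambda(t)\ge a$, and
\begin{equation}\label{eq:invariant}
 \Bigl[\log\frac{Z(t)}{Z(t^0)}-\sum_Bs_B\Bigr]+\bigl[t(E)-t^0(E)\bigr]
 \le\frac{2n}{\Lambda(t)}.
\end{equation}
They form a compact set containing $0$. Choose one that maximizes $\sum_Bs_B$. Every
$V$-join crosses every odd cut, so both brackets are nonnegative. In particular,
$t(E)\le3n/a\le n$.

If $\Lambda(t)>a$, increase $s_B$ slightly for the set in Lemma~\ref{lem:cut}. The
left side of \eqref{eq:invariant} has derivative
$\mu(\delta(B))-1+t(\delta(B))\le\Lambda^{-2}$. The right side has derivative
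$2\mu(\delta(B))\Lambda^{-2}\ge2\Lambda^{-2}$. Also $t(\delta(B))<1$. All constraints
are preserved, which contradicts maximality. Hence $\log Z(t)=-(a+C_1)n$.

We have $c(\log t)\le-\frac n2\log\beta-\sum_Bs_B$. With \eqref{eq:invariant}, this
gives $\Phi(\log t)\le\log\haf(A)+3n/a$, and then
$c(\log t)\le\log\haf(A)+(a+C_1+1)n$. Finally, set
\[
 \e^{y^*_{uv}}=\frac{t_{uv}}{(1+t(\delta(u)))(1+t(\delta(v)))}.
\]
These weights lie in $\W$. The change decreases $Z$ and increases $c$ by at most
$2t(E)\le6n/a$.
\end{proof}

\subsection{Scales and long edges}
Fix $t$ as in Lemma~\ref{lem:cut}, and fix a root $o\in V$. Write
$z(a,b,\ldots)=Z_{V\triangle a\triangle b\triangle\cdots}/Z$, and define
\[
 \pi_v=z(o,v),\qquad r_v=\pi_v^{-2},\qquad
 \zeta(a,b,c)=\frac{z(o,a,b,c)}{\pi_a\pi_b\pi_c}.
\]
These numbers are positive because $G$ is connected. The function $\zeta$ is
symmetric, and $\zeta(a,a,b)=r_a$. Applying Fact~\ref{fact:joins}(a) to
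$z(o,a,b,u)z(o,v)$ gives
\begin{equation}\label{eq:lip}
 |\zeta(a,b,u)-\zeta(a,b,v)|\le\zeta(a,u,v)+\zeta(b,u,v).
\end{equation}
For an edge $e=uv$ and a vertex $a$, put
\[
 \lambda_e=t_e\pi_u\pi_v,\qquad q^a_e=\lambda_e\zeta(a,u,v),\qquad
 \ell_e=\zeta(o,u,v),\qquad r_e=\min(r_u,r_v).
\]
By Fact~\ref{fact:joins}(c), $q^a_e=p+t_e^2(1-p)$, where $p$ is the probability of $e$
in a random $(V\triangle o\triangle a)$-join. With parts (b) and (d), this gives
\begin{equation}\label{eq:degree}
 \sum_{e\ni v}q_e^a\le D_v:=2+\mu(\delta(v))+t(\delta(v))\ \text{ for all }a,
 \qquad\sum_vD_v\le10n.
\end{equation}
It also gives $\mu_e\le q^o_e=\lambda_e\ell_e\le\mu_e+t_e^2$ and
$t_e^2\le q^u_e=\lambda_er_u$.

Let $\sigma_e=\max\{0,\log(\ell_e/r_e)\}$ and $\Sigma=\sum_e\mu_e\sigma_e$. Since
$\mu_e/t_e\le\ell_e/\sqrt{r_ur_v}\le\e^{\sigma_e}$, Lemma~\ref{lem:entropy} gives
\[
 \log Z=H(\mu)+\sum_e\mu_e\log t_e\ge-\Sigma-Cn.
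\]
Thus $\Sigma\ge\Lambda n$ if $C_1$ is large. Increasing $\Lambda$ only strengthens the
conclusion of Lemma~\ref{lem:cut}, so assume $\Sigma=\Lambda n$. Set
\[
 \theta=\Lambda^{-3},\qquad K=\Lambda^{18},\qquad k=\lceil100\log\Lambda\rceil .
\]

For each integer \emph{scale} $j$, let $\rho_j=\e^j$ and $V_j=\{v:r_v\le\rho_j\}$, and
put
\[
 \omega_v=(r_v/\rho_j)^\theta,\qquad\omega_e=(r_e/\rho_j)^\theta,\qquad
 w_{j,e}=\lambda_e\rho_j\omega_e .
\]
A \emph{cluster} is a pair $(j,B)$, where $B$ is a $1$-component of $G[V_j]$ for the
weights $w_j$. These weights grow by a factor $\e^{1-\theta}$ per scale, so the sets
$B$ form a laminar family.

Let $j(e)$ be the first scale at which both ends of $e$ lie in one cluster, and put
$\bar w_e=w_{j(e),e}$. Each cluster is $1$-connected for $\bar w$. Indeed, a cut either
splits a cluster of the previous scale, and we use induction, or all its edges have
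$j(e)=j$. Moreover,
\begin{equation}\label{eq:wbar}
 \bar w(E)\le Cn.
\end{equation}
To see this, consider the edges with $j(e)=j$. If an end $v$ lies outside $V_{j-1}$,
then $\bar w_e\le3q_e^v$, and \eqref{eq:degree} applies. The other edges join distinct
clusters of scale $j-1$. By Fact~\ref{fact:strong}, they contribute at most $3(q-1)$
when $q$ clusters merge.

An edge $e$ is \emph{long} for $(j,B)$ if it has an end in $B$ and
$\ell_e\ge K\rho_j/\omega_e$. Let $N_B$ count the long edges in a random $V$-join, and
let $a_B=\E N_B$. Define
\[
 \vol(B)=\sum_{v\in B}\Bigl(\omega_vD_v+\sum_{v\in e\subseteq B}\bar w_e^2/w_{j,e}\Bigr).
\]
Summing geometric series over $j$ shows that all clusters together have volume at most
$Cn/\theta$. The next lemma says that long edges nearly exclude one another.

\begin{lemma}[Exclusion]\label{lem:exclusion}
Every cluster satisfies $\E[N_B(N_B-1)]\le CK^{-1/3}a_B(\vol(B)+a_B)$.
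\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
Each edge is long at $\sigma_e/2-\log K-1$ scales or more. Summing over all clusters,
\begin{equation}\label{eq:many}
 \sum a_B\ge\Sigma/2-Cn\log\Lambda .
\end{equation}
Lemma~\ref{lem:exclusion} and Jensen's inequality give
$a_B\le1+C\Lambda^{-6}(1+\vol(B))$.

Call $(j,B)$ \emph{good} if $\vol(B)\le\Lambda^3$ and $(j+k,B)$ is also a cluster.
Clusters of larger volume have $a_B\le C\Lambda^{-3}\vol(B)$, so they contribute at most
$Cn$ to \eqref{eq:many}. The laminar family has at most $2n$ sets, so the other clusters
that are not good contribute at most $4kn$.

No long edge of a good cluster has both ends in $B$. Indeed, for $u\in B$, apply
Fact~\ref{fact:strong} to $\zeta(o,u,\cdot)$. By \eqref{eq:lip} and \eqref{eq:degree},
this function is at most $\rho_j(1+2\vol(B))<K\rho_j$ on $B$.

Let $b_B$ be the sum of $\mu_e$ over the edges of $\delta(B)$ that are not long. We
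claim that
\begin{equation}\label{eq:rest}
 \sum_{\text{good}}\bigl(b_B+t(\delta(B))\bigr)\le C\Lambda^{-3}\Sigma .
\end{equation}
At one scale an edge leaves at most two clusters. If it leaves a good cluster, then
$j<j(e)-k$. So \eqref{eq:wbar} gives
$\sum_{\text{good}}w_j(\delta(B))\le C\e^{-3k/4}n$.
\begin{itemize}
\item A boundary edge with $\ell_e\le\e K\rho_j\omega_e$ has $\mu_e\le3Kw_{j,e}$.
\item For any other boundary edge that is not long, $j-\log r_e$ lies strictly between
$(\sigma_e-\log K)/(1+\theta)$ and $(\sigma_e-\log K-1)/(1-\theta)$. This interval has
length at most $3\theta\sigma_e-1$, so it contains at most $3\theta\sigma_e$ scales.
These edges contribute at most $6\theta\Sigma$.
\item A boundary edge $e=ux$ with $u\in B$ has $t_e=\lambda_e\sqrt{r_ur_x}$. If
$x\in V_{j+k}$, this is at most $\e^{k/2}w_{j,e}$. Otherwise it is at most
$q_e^x\sqrt{\rho_j/r_x}$, and these terms sum to at most $C\e^{-k/2}n$ by
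\eqref{eq:degree}.
\end{itemize}
The choice of $k$ now gives \eqref{eq:rest}.

If a good cluster has even size, every $V$-join crosses it an even number of times. So
$N_B=1$ forces the use of a boundary edge that is not long. Hence
\[
 a_B\le\Pr(N_B=1)+\E[N_B(N_B-1)]\le b_B+a_B/2,
\]
and these clusters contribute at most $C\Lambda^{-3}\Sigma$ to \eqref{eq:many}. Every
good cluster has $a_B\le1+C\Lambda^{-3}$. For large $\Lambda$, there are therefore at
least $\Sigma/4$ good clusters of odd size. By \eqref{eq:rest}, one of them has
$b_B+t(\delta(B))\le C\Lambda^{-3}$. Since $\mu(\delta(B))=a_B+b_B$, this is the required
set.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exclusion}]
Write $\rho=\rho_j$ and $w=w_j$. Give each long edge a \emph{tail}, which is one of its
ends in $B$. A long edge $e$ with tail $u$ has $t_e^2\le\lambda_er_u\le q^o_e/K$. Therefore
\begin{equation}\label{eq:long}
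 q_e^o\le2\mu_e,\qquad\lambda_e\le\frac{2\mu_e\omega_u}{K\rho}.
\end{equation}
Let $m_v$ be the summand of $v$ in $\vol(B)$, plus the sum of $\mu_e$ over long edges with
tail $v$. Then $m(B)=\vol(B)+a_B$. Run the continuous time walk on $B$ that leaves $v$
along $e$ at rate $w_e/m_v$. Let $P_s$ be its semigroup. Put $s=K^{2/3}$, and let
$p(u,v)$ be the symmetric density of $P_{2s}$ with respect to $m$.

\emph{The walk spreads out.}
Write $\mathcal E(g)=\sum_{uv\subseteq B}w_{uv}(g(u)-g(v))^2$, and take norms in $L^2(m)$.
If $g$ has mean zero, Fact~\ref{fact:strong} for $g|g|$ and Cauchy--Schwarz give
\[
 \max g^2\le\sum_{uv\subseteq B}\bar w_{uv}|g(u)-g(v)|\,(|g(u)|+|g(v)|)
 \le\sqrt{2\mathcal E(g)}\,\|g\|.
\]
Since $\mathcal E(P_sg)\le\|g\|^2/(2s)$, we get $\max(P_sg)^2\le\|g\|^2/\sqrt s$. By
duality, $p(u,u)\le1/m(B)+1/\sqrt s$. The kernel $p-1/m(B)$ is positive semidefinite. Sum
it over pairs of long edges in the random join $J$, and remove the diagonal. Writing
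$u_e$ for the tail of $e$, we obtain
\begin{equation}\label{eq:spread}
 \frac{\E[N_B(N_B-1)]}{m(B)}\le\frac{a_B}{\sqrt s}
 +\sum_{e\ne f\text{ long}}p(u_e,u_f)\Pr(e,f\in J).
\end{equation}

\emph{The function $\zeta$ grows slowly along the walk.}
For any vertex $a$ and any $v\in B$, \eqref{eq:degree} gives
$\sum_{v'\in B}w_{vv'}\zeta(a,v,v')\le\rho\omega_vD_v\le\rho m_v$. By \eqref{eq:lip}, the
expectation of $\zeta(a,u,\cdot)$ along the walk started at $u$ grows at rate at most
$2\rho$. It starts at $r_u\le\rho$. Hence
\begin{equation}\label{eq:slow}
 \sum_vp(u,v)\,m_v\,\zeta(a,u,v)\le5\rho s .
\end{equation}

\emph{Two long edges are rarely used together.}
Let $e=ux$ and $f=u'x'$ be distinct long edges with tails $u,u'$, named so that
$\omega_{u'}\le\omega_u$. Removing both edges shows that
$\Pr(e,f\in J)\le t_et_fz(u,x,u',x')$. Fact~\ref{fact:joins}(a), applied to
$z(u,x,u',x')z(o,u)$, bounds this by
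\[
 \lambda_e\lambda_f\bigl[\zeta(x',u,u')\zeta(o,u,x)+\zeta(o,u,u')\zeta(x',u,x)
 +\zeta(x,u,u')\zeta(o,u,x')\bigr].
\]
By \eqref{eq:lip}, $\zeta(o,u,x')\le\ell_f+\zeta(o,u,u')+\zeta(x',u,u')$. Consequently
\[
 \Pr(e,f\in J)\le\lambda_f\bigl[\zeta(o,u,u')+\zeta(x',u,u')\bigr]
 \bigl(q_e^o+q_e^{x'}+q_e^{u'}\bigr)+\lambda_e\zeta(x,u,u')q_f^o .
\]
Multiply by $p(u,u')$ and sum. In the first term, fix $f$ and use
$\lambda_f\le2\mu_f\omega_u/(K\rho)$. The last factor sums to at most $3D_u$ over the
edges $e$ with tail $u$, and $\omega_uD_u\le m_u$. So \eqref{eq:slow} gives at most
$C\mu_fs/K$. In the second term, fix $e$. By \eqref{eq:long}, $q_f^o$ sums to at most
$2m_{u'}$ over the edges $f$ with tail $u'$. So \eqref{eq:slow} gives at most
$C\mu_es/K$. The right side of \eqref{eq:spread} is thus at most $CK^{-1/3}a_B$.
\end{proof}

\section{Computing monomial lower bounds}\label{sec:lower}
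We state three lemmas, deduce Proposition~\ref{prop:lower}, and then prove the lemmas.
Throughout, $t\in\W$ is the input and $t'$ ranges over $\W$. An \emph{efficient}
computation takes polynomial time of absolute degree, multiplied by a computable function
of the accuracy parameters.

The first lemma turns weights into distances. Many light edges can together make two
vertices close.

\begin{lemma}[Connections]\label{lem:connect}
Given $t$ and $\eps$, one can efficiently compute an integer metric $d$ on $V$ and
monomials $m_0$ and $m_{uv}$, all at most $1$ on $\W$, such that:
\begin{enumerate}
\item[(a)] $m_0(t)\ge\e^{-\eps n}$ and $m_{uv}(t)\ge\e^{-d(u,v)}$ for all $u,v$.
\item[(b)] If $U$ is the set of vertices appearing an odd number of times in a list of
pairs $u_iv_i$, then $Z_U(\eps t')\ge m_0(t')\prod_im_{u_iv_i}(t')$.
\item[(c)] $\sum_{uv\in E}t_{uv}\e^{d(u,v)/C}\le\poly(1/\eps)\,n$.
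\end{enumerate}
\end{lemma}

A \emph{layout} of a metric space $(V,d)$ consists of the following.
\begin{itemize}
\item A partition of $V$ into \emph{parts}, each divided into one or two \emph{classes}.
\item An \emph{anchor} $\alpha(v)\in V$ for each $v$, and a set $F$ of pairs called the
\emph{core}. The anchors of any one class lie in a single component of the graph $(V,F)$.
\item A set $X_0$ of \emph{exceptional} vertices. Each is a part by itself and is its own
anchor.
\end{itemize}
Write $d(F)$ for the total length of the core.

\begin{lemma}[Layouts]\label{lem:layout}
Given an integer metric on $V$ and $\eta>0$, one can efficiently list the outcomes of a
random layout with the following properties, for a computable bound $R_\eta$.
\begin{enumerate}
\item[(a)] Always $d(v,\alpha(v))\le R_\eta$, and parts with two classes have at most
$R_\eta$ vertices.
\item[(b)] The expectations of $|X_0|$, of $d(F)$, and of the number of parts with two
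classes are at most $\eta n$.
\item[(c)] For all $u,v$,
\[
 \E\bigl[(1+d(u,\alpha(u)))\,\1\{u\notin X_0,\ v\text{ is not in the part of }u\}\bigr]
 \le\eta\,d(u,v).
\]
\end{enumerate}
\end{lemma}

For $P\subseteq V$ and numbers $m_v\in(0,1]$, define
\[
 Y_P(t,m)=\sum_{J\subseteq E(G[P])}t^J\prod_{v\in P\setminus\partial J}m_v .
\]

\begin{lemma}[One part]\label{lem:part}
Given $t\in\W$, $\eps,h>0$, and $m\in[h,1]^P$, one can efficiently compute a monomial in
$(t',m')$ that is at most $Y_P$ on $\W\times(0,1]^P$ and at least $\e^{-\eps|P|}Y_P$ at
$(t,m)$. Here $h$ counts as an accuracy parameter.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Apply Lemma~\ref{lem:connect}. If $Z(t)\ge\e^{-an}$, Jensen's inequality gives
\[
 \sum_{uv\in E}\mu_{uv}d(u,v)\le C\log\frac{Z(t\e^{d/C})}{Z(t)}
 \le C\Bigl(\sum_{uv\in E}t_{uv}\e^{d(u,v)/C}+an\Bigr)\le a'n
\]
for a known $a'=\poly(a/\eps)\ge1$. Apply Lemma~\ref{lem:layout} with $\eta=(\eps/a')^2$.
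We build a monomial for each layout and return the one that is largest at $t$.

\emph{A sum that factors over parts.}
Put $m_v=m_{v\alpha(v)}$ and $m_F=m_0\prod_{uv\in F}m_{uv}$. Split $J\subseteq E$ into the
sets $J_P$ of edges inside parts and the set $J_\times$ of edges between parts. Call $J$
\emph{admissible} if $V\setminus\partial J$ meets every class in an even number of
vertices. With $s=(1-\eps)t'$, define
\[
 \widehat Z(t')=\sum_{J\text{ admissible}}\ \prod_{uv\in J_\times}s_{uv}m_um_v
 \ \prod_P\Bigl(s^{J_P}\prod_{v\in P\setminus\partial J_P}m_v\Bigr).
\]
The term of $J$ contains the factor $m_v$ for each $v\in U=V\setminus\partial J$. The pairs
$v\alpha(v)$ for $v\in U$, together with a suitable subset of $F$, form a list as in
Lemma~\ref{lem:connect}(b). Hence
\begin{equation}\label{eq:sprinkle}
 m_F\widehat Z(t')\le\sum_Js^JZ_{V\setminus\partial J}(\eps t')\le\e^{\eps n}Z(t').
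\end{equation}
For the last step, the middle sum runs over pairs of edge sets whose symmetric difference
is a $V$-join. An edge of that join contributes $t'_e$, and any other edge contributes at
most $1+\eps t'_e$.

\emph{The hub graph.}
Form a multigraph with one hub for each class. It contains the edges between parts, and one
further edge $e_P$ between the two classes of each part $P$ that has two. Given $J$, select
$J_\times$, and select $e_P$ when $P\setminus\partial J_P$ meets the first class of $P$ in
an odd number of vertices. Let $T$ consist of the last class of each part of odd size. Then
$J$ is admissible exactly when the selected edges form a $T$-join.

For a part with two classes, split $Y_P(s,m)=Y_{P,0}+Y_{P,1}$ according to the state of
$e_P$. If one of these sums is empty, fix the corresponding coordinate in what follows. Let
$\theta_c=\eta^{-1/2}$ for exceptional hubs $c$, and $\theta_c=\eta^{1/2}$ for the others.
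For $x$ in the $T$-join polytope, the Gibbs variational principle and
Lemma~\ref{lem:entropy} give
\begin{align}
 \log\widehat Z(t')\ge{}&\sum_e\h(x_e)-40\sum_c\Bigl(\theta_c+\frac{x(\delta(c))}{\theta_c}\Bigr)
 +\sum_{uv\text{ between parts}}x_{uv}\log(s_{uv}m_um_v)\notag\\
 &+\sum_{P:\text{ one class}}\log Y_P
 +\sum_{P:\text{ two classes}}\bigl[(1-x_{e_P})\log Y_{P,0}+x_{e_P}\log Y_{P,1}\bigr].
 \label{eq:program}
\end{align}
Replace each $Y_P$ by the monomial of Lemma~\ref{lem:part}, with $h=\e^{-R_\eta}$. Replace
$Y_{P,0}$ and $Y_{P,1}$ by their tangent monomials, found by enumeration. At $t'=t$, the
right side is an explicit concave function of $x$. Maximize it within $\eps n$
using~\cite{EJ,GLS}. For this fixed $x$, the right side is affine in $\log t'$. With
\eqref{eq:sprinkle}, it gives a monomial $M\le Z$ on $\W$.

\emph{Accuracy.}
A random $V$-join $J$ at weights $t$ is admissible. Let $x$ be the mean of its selected
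edges. The entropy of $J$ is at most $\sum_e\h(x_e)$ plus the entropies of the $J_P$, each
conditioned on the state of $e_P$ when that edge exists. Also, every vertex of
$P\setminus\partial J_P$ is an end of an edge in $J_\times$. Apply the Gibbs principle
inside each part and compare with \eqref{eq:program} at this $x$. We find that
$\log(Z(t)/M(t))$ is at most
\[
 C\eps n+d(F)+2\!\!\sum_{uv\text{ between parts}}\!\!\mu_{uv}\bigl[d(u,\alpha(u))+d(v,\alpha(v))\bigr]
 +40\sum_c\Bigl(\theta_c+\frac{x(\delta(c))}{\theta_c}\Bigr).
\]
Here we used $\mu(E)\le2n$. Now average over layouts. By Lemma~\ref{lem:layout}, the two
middle terms have mean at most $C\eta a'n$, and so does the total of $x(\delta(c))$ over
hubs that are not exceptional. The exceptional hubs number at most $\eta n$ on average, and
their total of $x(\delta(c))$ is at most $4n$. So the whole expression has mean at most
$C(\eps+\sqrt\eta\,a')n\le C\eps n$. Some layout does at least this well. Rescale $\eps$.
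\end{proof}

\subsection{Connections through light edges}
\begin{proof}[Proof of Lemma~\ref{lem:connect}]
Open each edge independently with probability $\eps t'_e$. For $v\notin R$, let
$w_{t'}(v,R)$ be the total $t'$-weight of simple paths from $v$ to $R$ with at most three
edges. Given that one such path is open, the expected number of open ones is at most
$3+9+27$. By the second moment method, $v$ is connected to $R$ with probability at least
$\eps^3w_{t'}(v,R)/39$. Let $m(v,R)$ be the tangent monomial of this bound at $t$.

Let $i_0=\lceil C\log(2/\eps)\rceil$. For each integer $i\ge i_0$, put $\kappa=\e^{-i}$ and
take the $\kappa$-components of the graph of edges with $t_e\le\kappa^4$. A component $B$
that is not a singleton has at least $\kappa^{-3}$ vertices, so only $O(\log n)$ values of
$i$ produce any.

In such a $B$, sample vertices pairwise independently at a rate between $\kappa^2$ and
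$2\kappa^2$. By Chebyshev's inequality, a given vertex has weight below $\kappa^3/2$ to the
sample with probability at most $4\kappa$. Add these vertices to the sample. Enumerating a
sample space of polynomial size gives $D\subseteq B$ with $|D|\le6\kappa|B|$, such that
every vertex of $B\setminus D$ has weight at least $\kappa^3/2$ to $D$.

The weights $w_t(a,b)$ make $D$ $\lambda$-connected for $\lambda=\kappa^7/48$. To see this,
extend a bipartition of $D$ to $B$ by sending each vertex to a side to which it has weight
at least $\kappa^3/4$. The edges of the resulting cut weigh at least $\kappa$. Extend them
to paths between the two sides of $D$, and note that each path arises at most three times.

Order $D$ as $v_1,v_2,\ldots$, always choosing next the vertex with the largest weight
$\beta_l=w_t(v_l,\{v_1,\ldots,v_{l-1}\})$. For $\beta>0$, cut the order into blocks before
every $l\ge2$ with $\beta_l\le\beta$. Each vertex has weight at most $\beta$ to the earlier
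blocks, and each block has boundary at least $\lambda$. So there are at most
$2\beta|D|/\lambda$ such $l$. Integrating gives $\sum_{l\ge2}\log(\lambda/\beta_l)\le2|D|$.
Let $m_0$ be the product of the monomials $m(v_l,\{v_1,\ldots,v_{l-1}\})$ over all $i$, $B$,
and $l\ge2$. Then $-\log m_0(t)\le Cn\sum_{i\ge i_0}i\e^{-i}\le\eps n$.

Now define links. Each edge $e$ is a link with monomial $\eps t'_e$. Each $v\in B$ is linked
to $v_1$, with monomial $1$ if $v\in D$ and $m(v,D)$ otherwise. A link with monomial $m$ has
length $\max\{1,\lceil-\log m(t)\rceil\}$. Let $d$ be the shortest path metric, and let
$m_{uv}$ be the product of the monomials along a shortest path. This gives (a).

Each factor of $m_0\prod_im_{u_iv_i}$ is at most the probability of an increasing event. If
all these events occur, then every pair $u_iv_i$ is connected, so the open edges contain a
$U$-join. That has probability at most $Z_U(\eps t')$ by a union bound. Increasing events
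are positively correlated~\cite{Har}, which proves (b).

Finally, an edge has $d$-length at most $Ci$ if it has weight above $\kappa^4$ or lies inside
a $\kappa$-component. By Fact~\ref{fact:strong}, the other edges weigh at most $\e^{-i}n$ in
total. Summing over $i$ proves (c).
\end{proof}

\subsection{Partitioning a metric space}
\begin{proof}[Proof of Lemma~\ref{lem:layout}]
We may assume that $1/\eta$ is a large integer, and it suffices to get $C\eta$ in place of
$\eta$. Set
\[
 k=1/\eta,\quad\Theta=3^k,\quad N=\Theta k^3,\quad K=1000^N,\quad I=Kk^3,\quad R=2^I.
\]
Let $X$ be the set of points $v$ whose closed ball of radius $r$ contains at least
$r/(4\Theta)$ points for every $r\le R$.

We use three independent random \emph{rounds}. A round covers some points, groups them into
cells, and gives them anchors. An uncovered point is its own cell and anchor. Each round will
satisfy
\begin{equation}\label{eq:round}
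 \E\bigl[(1+d(u,\alpha(u)))\,\1\{u\text{ is covered},\ v\text{ is not in its cell}\}\bigr]
 \le C\eta\,d(u,v).
\end{equation}
We call the quantity inside the expectation the cost. In the first two rounds, each cell has
a single anchor, which belongs to the cell.

\emph{Round 1: sparse points.}
Each point of $V\setminus X$ starts as a cluster, with a ball of radius zero. Every radius
grows at a speed equal to the size of its cluster. Two clusters merge when the radii of two
of their points add up to the distance between those points. Merges are performed one at a
time. At time $\tau$, the largest value of $r_v+d(v,v')+r_{v'}$ over a cluster of size $q$ is
at most $2\tau q$. Indeed, it grows at speed $2q$ and is subadditive under merging.

Up to time $\Theta$, every cluster has fewer than $R$ points. Otherwise, follow the larger
side of each merge back to a single point $v$. For $4\Theta<r\le R$, some cluster on this
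chain has size between $r/(4\Theta)$ and $r/(2\Theta)$, and so has diameter at most $r$. This
would put $v$ in $X$.

Choose $\tau$ among the multiples of $1/R$ in $[1,\Theta)$, with probability proportional to
$1/\tau$. The cell of a cluster is the union of its balls at time $\tau$. These cells are
disjoint and cover $V\setminus X$. A time at which the cell of $u$ has a cluster of size $q$
and misses $v$ contributes at most $3q/(R\log\Theta)$ to the expected cost. By the next time,
the first ball that covered $u$ has grown by at least $q/R$. Once it has grown by $d(u,v)$,
it contains $v$. So the expected cost is at most $3(d(u,v)+1)/\log\Theta$ for $u\ne v$.

\emph{Round 2: small components.}
For $s=2,4,\ldots,2^I$, join two points of $X$ if their distance is at most $4s$. Call a
component \emph{small} if its diameter is at most $Ks$. Activate each scale $s$ independently
with probability $\eta/K$, and choose a uniform integer radius in $[s,2s)$. At active scales,
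take the neighborhoods of that radius around the small components. Any two of these sets are
nested or disjoint. The cells are the maximal ones.

The scales $s<d(u,v)$ contribute at most $\sum_s(\eta/K)(K+3)s\le C\eta\,d(u,v)$ to the
expected cost. At a scale $s\ge d(u,v)$, separation requires $s<d(v,X)\le3s$. This holds for
at most two scales, and separation then has probability at most $(\eta/K)d(u,v)/s$. This
proves \eqref{eq:round}.

A point that lies in small components at $Kk^2$ or more scales is uncovered with probability
at most $\eta$. By averaging, there is a scale $s$ at which at most $\eta n$ of the other
points lie in small components. Fix this $s$, and let $X'$ be the union of the components
that are not small. The last round will cover $X'$.

\emph{Round 3: forests with little branching.}
A maximal subset of $X'$ with pairwise distances above $2s$ has at most $4\Theta n/s$ points,
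by the definition of $X$. Inside each component, connect these points by a tree with edges of
length at most $8s$. Each tree has at least $K/16$ points. The resulting forest $F_0$ has
length at most $32\Theta n$ and at most $\kappa=64\Theta n/(Ks)$ trees.

Put $\rho_j=8s\cdot1000^j$. We construct forests $F_j$ on points of $X'$, for $j\le N$. Each
has at most $\kappa$ trees, has edges of length at most $\rho_j$, and has a vertex within
$\rho_j/2$ of every point of $X'$.

Given $F_j$, write $\rho=\rho_j$. Working up from the leaves, divide $F_j$ into edge-disjoint
subtrees called \emph{segments}. Each has length at most $300\rho$, and all but at most one
per tree have length at least $100\rho$. Two segments are adjacent if their distance is at
most $6\rho$. A segment is \emph{branching} if it has at least three neighbors.

In the segment graph, choose a maximal set of branching segments at pairwise distance at
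least three. Grow a breadth first forest of depth three from them, and let $b_j$ be its number
of nodes. It contains every branching segment and every neighbor of one. A tree of this forest
with $q$ nodes has at least $\max\{3,(q-1)/3\}$ leaves, so $\sum\max\{0,\deg-2\}\ge q/10$ over
its nodes. Extend the forest to a spanning forest of the segment graph, giving priority to
pairs of segments that intersect. At most $b_j+\kappa$ of its edges join disjoint segments.
Its components with a branching segment have at least $b_j/10$ leaves in total. Delete these
leaves. Join the remaining segments by shortest pairs as the spanning forest prescribes, and
remove cycles. The result $F_{j+1}$ has the stated properties, and
\[
 d(F_{j+1})\le d(F_j)-100\rho(b_j/10-\kappa)+6\rho(b_j+\kappa).
\]
Since $\kappa\rho_N\le C\Theta n$, it follows that
\begin{equation}\label{eq:branch}
 \sum_{j<N}b_j\rho_j\le C\Theta n,\qquad d(F_j)\le C\Theta n .
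\end{equation}

Choose $j<N$ uniformly. The edges of the segment graph between nonbranching segments form
paths and cycles. Number the edges along each, and cut those in one uniformly random residue
class modulo $k$. Call the remaining components of the segment graph \emph{groups}. Choose a
uniform integer $\rho'\in[\rho,2\rho)$. Assign each point to the first segment, in a fixed
order, within distance $\rho'$ of it, if there is one. This covers $X'$. The points assigned
to one group form a cell.

A group with a branching segment has one class. Put its segments in the core, with pairs that
connect them, and anchor each point at the nearest vertex of its segment. These groups have at
most $Ckb_j$ segments altogether. By \eqref{eq:branch}, the core has expected length at most
$Ck\Theta n/N\le C\eta n$.

Any other group is a path or cycle of at most $2k$ segments, and at most two of them meet a cut
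edge. Place an anchor in each of those, or a single anchor anywhere in the group if there are
none. Each point takes the nearest anchor of its group, and this determines its class. The
number of groups is at most $d(F_j)/\rho_j+\kappa$, which has mean at most $C\eta n$.

We check \eqref{eq:round}, writing $d=d(u,v)$. The cost never exceeds $Ck\rho$.
\begin{itemize}
\item If $d>k^2\rho$, the cost is at most $C\eta d$.
\item The range $\rho<d\le k^2\rho$ occurs for $O(\log k)$ values of $j$, and the cost is then
at most $Ckd$.
\item If $d\le\rho$ and $v$ is uncovered, then $\rho/2<d(v,X')\le3\rho$. This occurs for at
most one $j$, and then with probability at most $d/\rho$.
\item If $d\le\rho$ and $v$ is in another group, then the segments of $u$ and $v$ are joined
by a cut edge. The segments within $3\rho$ of $u$ are pairwise adjacent, so there are at most
three of them. Thus $u$ and $v$ receive different segments with probability at most $3d/\rho$.
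Independently, the edge between those segments is cut with probability at most $\eta$. The cost
in this case is at most $C\rho$.
\end{itemize}
The total is at most $C(\eta+k\log k/N)d\le C\eta d$.

\emph{Composition.}
Move each vertex to its anchor in round 1, and then move that point to its anchor in round 2.
Give the vertex the cell, class, and anchor that the resulting point has in round 3. A vertex is
exceptional if it is uncovered in all three rounds. There are at most $2\eta n$ of these on
average. By \eqref{eq:round}, each of the two moves multiplies expected distances by at most
$1+C\eta$. Vertices in different final parts are separated in every round, so adding the three
costs gives (c).

All anchor distances are bounded by a function $R'$ of $\eta$, and so is the distance between
the two anchors of a part. If a part with two classes has more than $R'/\eta$ vertices, merge its
classes and add its pair of anchors to the core. This adds at most $\eta n$ to $d(F)$, and gives
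(a) and (b). The number of random outcomes is bounded in terms of $\eta$.
\end{proof}

\subsection{Counting inside one part}
\begin{proof}[Proof of Lemma~\ref{lem:part}]
Choose a large even integer $\Delta$. Distribute the edges at each vertex among $\Delta$
\emph{ports}, so that each port has either a single edge or total $t$-weight at most $4/\Delta$.
Restrict $Y_P$ to edge sets that use each port at most once, imposing this one vertex at a time.
Deleting two edges preserves the earlier restrictions and changes at most four parities. So at
each stage, two given edges $e,f$ are both present with probability at most $h^{-4}t_et_f$. At
$(t,m)$, the restriction therefore keeps at least a fraction $(1-4h^{-4}/\Delta)^{|P|}$ of the
sum.

Replace each vertex $v$ by a chain of $\Delta-1$ triangles, with consecutive triangles joined by
disjoint edges. All gadget edges have weight one. There are $\Delta+1$ free corners. Deleting a
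set of free corners leaves exactly one perfect matching if the set has odd size, and none
otherwise. This holds because parity determines each joining edge in turn. Use $\Delta$ free
corners as the ports. Let the last free corner be unmatched with weight $m_v$, and let every other
gadget vertex be unmatched with weight $\chi m_v$. Denote the weighted sum over all matchings of
this graph by $\widetilde Y$. A gadget has at most $16^\Delta$ matchings. Hence
\[
 \widetilde Y(t',m')\le(1+16^\Delta\chi)^{|P|}Y_P(t',m')\quad\text{everywhere},\qquad
 \widetilde Y(t,m)\ge(1-4h^{-4}/\Delta)^{|P|}Y_P(t,m).
\]

Divide each edge weight by the weights of leaving its two ends unmatched. Then
Fact~\ref{fact:klm} applies at $(t,m)$, with $\Gamma=4(\chi h)^{-2}$. The tangent monomial of
$\widetilde Y$ has exponent $\nu_e$ on $t'_e$ and exponent $\nu_v$ on $m'_v$. Here
$\nu_e\le t_e(\chi h)^{-2}$ is the probability of $e$, and $\nu_v$ is the expected number of
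unmatched vertices in the gadget of $v$. Fact~\ref{fact:klm} supplies
$\bar\nu_e\in[\nu_e,(1+\xi)\nu_e]$ and $\bar\nu_v\in[\nu_v,\nu_v+3\Delta\xi]$. Using these
exponents increases the logarithm of the monomial by at most
\[
 \xi\sum_e\nu_e\frac{t'_e}{t_e}+3\Delta\xi|P|\log\frac1h
 \le\xi|P|\Bigl((\chi h)^{-2}+3\Delta\log\frac1h\Bigr)
\]
anywhere on $\W\times(0,1]^P$. Lower the logarithm of the coefficient by this amount and by
$16^\Delta\chi|P|$, and use a lower estimate for $\widetilde Y(t,m)$. The result is at most $Y_P$
everywhere. Choosing $\Delta$, then $\chi$, then $\xi$ in terms of $h$ and $\eps$ makes the total
loss at $(t,m)$ at most $\eps|P|$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{OAIb} OpenAI. Manuscript on entropy and face dimension of the perfect matching polytope. Cited from memory for credit only; the reference has not been verified.
\end{thebibliography}

\end{document}
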